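\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\tr}{\textnormal{tr}}
\newcommand{\bpr}{\noindent \textbf{Proof}: ~}
\newcommand{\epr}{~$\blacksquare$\medskip}
\newcommand{\eps}{\varepsilon}

\title{Operator norm localization and subgraphs of large girth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\baselineskip=16pt

\maketitle

\begin{abstract}
We determine the obstructions to operator norm localization, and hence to
property A and to exactness of finitely generated groups. A connected graph of
bounded degree fails operator norm localization if and only if it contains, as
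subgraphs, uniformly bounded subdivisions of finite cubic graphs of arbitrarily
large girth. A metric space of bounded geometry fails it if and only if the free
group of rank two acts on the space with bounded displacement and with finite
orbits of arbitrarily large girth. Both statements come from a quantitative
theorem: a finite graph of bounded degree which cannot be cheaply cut into pieces
with at most $S$ vertices has a subgraph whose cycle rank is proportional to the
number of vertices and whose girth is at least of order $\log S$. This order is
optimal. We also bound the girth of the possible obstructions in Thompson's
groups.
\end{abstract}

\section{Introduction}

A metric space has the operator norm localization property if the norm of an
operator of finite propagation can be detected on vectors with support of
controlled diameter. Chen, Tessera, Wang and Yu \cite{CTWY} introduced this
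property, derived it from metric sparsification, showed that expanders do not
have it, and asked for a geometric characterization. For spaces of bounded
geometry it is now known to be equivalent to metric sparsification, to Yu's
property A and to uniform local amenability \cite{BNSWW,S,E}. For a finitely
generated group it is equivalent to exactness \cite{HR,Oz}. These results
describe the spaces which have the property. In this paper, we describe what a
space must contain when it does not.

Willett \cite{Wi} proved that finite graphs with bounded degrees, minimal degree
at least $3$ and girth tending to infinity do not have property A. Such graphs
need not be expanders and can even embed coarsely into Hilbert space \cite{AGS}.
They are the input of Osajda's construction of non-exact groups \cite{Os}. Our
main result, Theorem~\ref{main}, says that there is no other obstruction. A
connected graph of bounded degree fails operator norm localization exactly when
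it has finite subgraphs of arbitrarily large girth and of average degree at least
some constant greater than $2$. These subgraphs can be taken to be bounded
subdivisions of cubic graphs. In particular, they occur in every Cayley graph of
every finitely generated non-exact group. The proof gives an approximate min-max
relation, valid for all finite graphs of bounded degree, between the cost of
cutting a graph into small pieces and the cycle ranks of its subgraphs of large
girth (Proposition~\ref{easy} and Theorem~\ref{minmax}).

This is the analogue for property A of the geometric and measurable solutions of
von Neumann's problem on amenability, due to Benjamini and Schramm \cite{BS},
Whyte \cite{Wh}, and Gaboriau and Lyons \cite{GL}. The closest earlier work is
that of Kun \cite{K}, who finds spanning subgraphs of large girth in a
\emph{power} of a graph with good local expansion, and of Benjamini, Fraczyk and
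Kun \cite{BFK}, who find spanning expanders of large girth in regular graphs whose
expansion is sufficiently large. The Lipschitz form of our criterion is close to
what one gets by combining \cite{K} with \cite{E}. The new point is that we find
subgraphs of the given graph, however small its expansion is. We use a Poisson
collection of random walks, an idea related to Bowen's finitary interlacements
\cite{B}. We let the walks cross, and remove the resulting short cycles by a
homological argument.

In the last section we consider Thompson's groups, whose exactness is a
well-known open problem (see \cite{AGuS} for their coarse geometry). We do not
settle this problem. We prove that an obstruction with $n$ vertices in one of
these groups has girth at most $(\log n)^{o(1)}$.

\section{Operator norm localization and large girth}

In this section, we fix the terminology and check that cubic graphs of large
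girth obstruct operator norm localization.

All metric spaces in this paper are discrete and have bounded geometry: for each
$r$, the balls of radius $r$ have uniformly bounded cardinality. Let $H$ be a
separable infinite dimensional Hilbert space. An operator on
$\ell^2(X,\nu)\otimes H$ has propagation at most $r$ if its matrix entries vanish
at all pairs of points at distance greater than $r$.

\begin{defn}(\cite{CTWY}) Let $X$ be a metric space.
\begin{itemize}
\item[(i)] $X$ has the operator norm localization property if there are $c>0$ and
$f:\N\to\N$ as follows. For every locally finite measure $\nu$ and every bounded
operator $T$ on $\ell^2(X,\nu)\otimes H$ of propagation at most $r$, some unit
vector $\xi$ with support of diameter at most $f(r)$ satisfies
$\|T\xi\|\geq c\|T\|$.
\item[(ii)] $X$ has the metric sparsification property if there are $c>0$ and
$f:\N\to\N$ as follows. For every $m$ and every finite measure $\mu$, there is a
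family of sets of diameter at most $f(m)$, at mutual distance at least $m$, whose
union has measure at least $c\mu(X)$.
\end{itemize}
\end{defn}

By Proposition 4.1 of \cite{CTWY}, the second property implies the first.

Graphs have no loops or multiple edges, and subgraphs need not be induced. The
girth of a graph is the least length of a cycle, and is infinite for a forest. The
cycle rank of a finite graph is the dimension of its cycle space over $\Z/2\Z$. It
equals $|E|-|V|$ plus the number of components. An $L$-subdivision of a graph is
obtained by replacing each edge by a path of length at most $L$. A map from the
vertices of a graph to a metric space is $L$-Lipschitz if adjacent vertices go to
points at distance at most $L$.

\begin{defn}
Let $\eta>0$. A non-empty finite graph $(V,E)$ is $\eta$-dense if
$|E|\geq(1+\eta)|V|$.
\end{defn}

The following proposition is a form of Willett's theorem \cite{Wi}.

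\begin{prop}\label{obstruct}
Assume that, for some $L\in\N$, finite cubic graphs of arbitrarily large girth
admit injective $L$-Lipschitz maps to $X$. Then $X$ does not have the operator
norm localization property.
\end{prop}
\bpr Assume that it does, with constant $c$ and function $f$. Choose $j\geq1$ with
$(2\sqrt2/3)^j<c$, and let $N$ bound the cardinality of the subsets of $X$ of
diameter at most $f(jL)$. Take one of the given graphs $Y$ of girth greater than
$3^{j+1}N$ and identify its vertices with their images. Let $T$ be its adjacency
operator, extended by zero to $\ell^2(X)$ and tensored with the identity of $H$.
Then $T^j$ has norm $3^j$ and propagation at most $jL$.

Let $\xi$ be supported on at most $N$ points. The $j$-neighborhood in $Y$ of those
which lie in $Y$ has at most $3^{j+1}N$ vertices, so it induces a forest. The
vector $T^j\xi$ can be computed in this forest. The adjacency operator of a forest
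of degree at most $3$ has norm at most $2\sqrt2$. Hence
$\|T^j\xi\|\leq(2\sqrt2)^j\|\xi\|$, which contradicts the choice of $j$.\epr

\section{Sparsification of finite graphs}

In this section, we introduce the two invariants of a finite graph that we shall
compare, and we relate the first of them to metric sparsification. From now on,
$\Delta\geq3$ is a bound on the degrees and $0<\eps\leq1$.

\begin{defn}
Let $G$ be a finite graph with $n\geq1$ vertices. We denote by $\kappa_S(G)$ the
least number of edges whose removal leaves components with at most $S$ vertices,
divided by $n$. We denote by $\beta_g(G)$ the largest cycle rank of a subgraph of
girth greater than $g$, divided by $n$.
\end{defn}

We need the standard ball growing argument.

\begin{lem}\label{balls}
Let $G$ have $n$ vertices and degree at most $\Delta$. One can remove at most
$\eps n$ edges so that every remaining component has radius at most
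$2\Delta\eps^{-1}\log n$. Consequently, if the girth of $G$ is greater than
$1+4\Delta\eps^{-1}\log n$, then its cycle rank is at most $\eps n$.
\end{lem}
\bpr Let $B_r$ be the ball of radius $r$ about a vertex, and take the least $r$
with $|B_{r+1}|\leq(1+\eps/\Delta)|B_r|$. Then $(1+\eps/\Delta)^r\leq n$, so
$r\leq2\Delta\eps^{-1}\log n$. At most $\eps|B_r|$ edges leave $B_r$. Remove them
and repeat in the complement of $B_r$. For the last assertion, a graph of radius
$r$ and girth greater than $2r+1$ is a tree, and removing an edge lowers the cycle
rank by at most one.\epr

\begin{prop}\label{easy}
Let $G$ be a finite graph of degree at most $\Delta$. If
$g\geq1+4\Delta\eps^{-1}\log S$, then $\beta_g(G)\leq\kappa_S(G)+\eps$.
\end{prop}
\bpr Cut $G$ optimally into components with at most $S$ vertices. Given a subgraph
of girth greater than $g$, apply Lemma~\ref{balls} to its part in each
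component.\epr

The next section proves a converse. To use it, we shall pass from counting
measures to arbitrary measures. This step is due to Elek \cite{E}, and we include
a proof.

\begin{lem}\label{weights}
Let $G$ be a countable graph of degree at most $\Delta$. Assume that for every
$\eps$ there is $S$ such that all finite subgraphs of $G$ satisfy
$\kappa_S\leq\eps$. Then for every $\theta>0$ there is $S$ with the following
property. For every finite measure $\mu$ on the vertex set $V$, there is
$D\subseteq V$ such that $\mu(D)\leq\theta\mu(V)$ and every component of $G-D$ has
at most $S$ vertices.
\end{lem}
\bpr Take an integer $K\geq\max\{2,(\Delta+2)/\theta\}$, and let $S$ correspond to
$\eps=K^{-K-1}$. Delete the vertices of measure zero, and every vertex $x$ having a
neighbor $y$ with $\mu(y)>K\mu(x)$. Their total measure is at most
$\Delta\mu(V)/K$. On the remaining graph, the function
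$\lfloor\log_K\mu(x)\rfloor$ changes by at most one along an edge. Delete the
vertices at which it lies in a fixed residue class modulo $K$, chosen so that
their measure is at most $\mu(V)/K$.

On each remaining component $C$, the weights differ by a factor of at most $K^K$.
In particular $C$ is finite. We can cut it into pieces with at most $S$ vertices
by removing at most $\eps|C|$ edges. Delete one endpoint of each of these edges.
This costs at most $\eps K^K\mu(C)=\mu(C)/K$.\epr

\section{Random walks and subgraphs of large girth}

In this section, we construct subgraphs of large girth and large cycle rank. The
result is the following.

\begin{thm}\label{minmax}
There is an absolute constant $C$ with the following property. Let $G$ be a finite
graph of degree at most $\Delta$, let $M=(2\Delta/\eps)^C$, and let $g\geq3$ and
$S\geq M^g$ be integers. If $\kappa_S(G)>\eps$, then
$$\beta_g(G)\geq 1/M.$$
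If moreover $g\geq2M$, then $G$ has a $\frac1{2M}$-dense subgraph of girth greater
than $g$.
\end{thm}

By Proposition~\ref{easy}, the exponential relation between $S$ and $g$ cannot be
improved.

We first show that it is enough to find connected subgraphs which meet in a
pattern of large girth. The intersection graph of a family $(W_i)_{i\in I}$ of
subgraphs has vertex set $I$, and two distinct indices are adjacent if the
corresponding subgraphs have a common vertex.

\begin{lem}\label{nerve}
Let $(W_i)_{i\in I}$ be a finite family of finite connected subgraphs of a graph.
Assume that its intersection graph $N$ has girth greater than $g\geq3$. Then
$U=\bigcup_iW_i$ has a subgraph of girth greater than $g$ with the same cycle rank
as $N$.
\end{lem}
\bpr We use chains with coefficients in $\Z/2\Z$. Write $[i,j]$ for the edge of $N$
joining $i$ and $j$, and put $[i,i]=0$. As $N$ has no triangle, a vertex of $U$
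lies in at most two members of the family. Therefore
\begin{equation}\label{triple}
[i,j]+[j,l]=[i,l]\quad\text{whenever $W_i$, $W_j$, $W_l$ have a common vertex.}
\end{equation}
For each vertex $x$ of $U$, choose $\pi(x)$ with $x\in W_{\pi(x)}$. For an edge
$xy$ of $W_i$, put
$$\phi(xy)=[\pi(x),i]+[i,\pi(y)].$$
By (\ref{triple}), this does not depend on $i$. Extend $\phi$ linearly. It commutes
with the boundary maps, so it sends the cycle space of $U$ to that of $N$.

Consider a closed path in $U$ made of $m$ consecutive paths, lying in
$W_{i_1},\ldots,W_{i_m}$. By (\ref{triple}), its image under $\phi$ is
$$[i_1,i_2]+\cdots+[i_{m-1},i_m]+[i_m,i_1].$$
This has two consequences. Since the $W_i$ are connected, every cycle of $N$ is
obtained in this way, so $\phi$ is onto the cycle space of $N$. Also, the image of
a cycle of length at most $g$ is supported on at most $g$ edges, so it is zero.

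Choose a spanning tree in each component of $U$. The fundamental cycles of the
other edges span the cycle space of $U$. Select among these edges a set whose
fundamental cycles are sent bijectively to a basis of the cycle space of $N$. Let
$Y$ be the union of the trees and the selected edges. Then $\phi$ is an isomorphism
from the cycle space of $Y$ to that of $N$. In particular, $Y$ has no cycle of
length at most $g$.\epr

Our subgraphs $W_i$ will be traces of random walks. Let $0<h\leq1$. We call a
non-empty finite graph an $(h,S)$-expander if at least $h|A|$ edges leave every set
$A$ of at most $S$ vertices. For such a graph, of degree at most $\Delta$, let
$\mathcal{L}$ be the Laplacian and put
$$P=I-\frac{\mathcal{L}}{2\Delta},\qquad b=\frac{h^2}{8\Delta^2}.$$
The matrix $P$ is symmetric and stochastic, and $0\leq P\leq I$ as an operator. The
following estimate is standard (see for instance \cite{GMT}).

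\begin{lem}\label{heat}
For every vertex $x$ and every integer $t\geq0$, we have
$P^t(x,x)\leq2e^{-bt}+2/S$.
\end{lem}
\bpr Let $u\geq0$ be supported on at most $S$ vertices. Applying the expansion to
the level sets of $u^2$, and then the Cauchy--Schwarz inequality, we get
$$h\|u\|^2\leq\sum_{xy\in E}|u(x)^2-u(y)^2|
\leq\sqrt{2\Delta}\,\|u\|\,\langle\mathcal{L}u,u\rangle^{1/2}.$$
Let $v$ be a probability vector and put $u=\max\{v-1/S,0\}$. Then $u$ is supported
on at most $S$ vertices, $\|u\|^2\geq\|v\|^2-2/S$, and
$\langle\mathcal{L}v,v\rangle\geq\langle\mathcal{L}u,u\rangle$. Hence
$$\|Pv\|^2\leq\langle Pv,v\rangle\leq\|v\|^2-2b\left(\|v\|^2-2/S\right).$$
By induction, $P^{2s}(x,x)=\|P^s\delta_x\|^2\leq(1-2b)^s+2/S$. Since
$P^{2s+1}\leq P^{2s}$ as operators and $e^b\leq2$, the lemma follows.\epr

We now fix the parameters
\begin{equation}\label{param}
B=\frac3b,\qquad\Lambda=18B^2,\qquad k=\lceil16\Lambda^4B^3\rceil,\qquad
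\lambda=\frac{\Lambda}{k^2}.
\end{equation}
They depend only on $h$ and $\Delta$. Note that $\sum_{s\in\Z}e^{-b|s|}\leq B$.

\begin{prop}\label{soup}
Let $G$ be an $(h,S)$-expander with $n$ vertices and degree at most $\Delta$. Let
$g\geq3$ be an integer with $S\geq16\Lambda k^2(2\Lambda)^g$. Then $G$ has a
subgraph of girth greater than $g$ and cycle rank at least $\lambda n$.
\end{prop}
\bpr On the finite set of sequences $\gamma=(\gamma_0,\ldots,\gamma_{k-1})$ of
vertices, consider the measure
$$\nu(\gamma)=\lambda P(\gamma_0,\gamma_1)\cdots P(\gamma_{k-2},\gamma_{k-1}).$$
Its total mass is $\lambda n$, and
\begin{equation}\label{marginal}
\nu(\gamma_i=x)=\lambda,\qquad
\nu(\gamma_i=x,\ \gamma_j=y)=\lambda P^{|i-j|}(x,y).
\end{equation}
Take a Poisson process of intensity $\nu$. Each of its points is a walk, whose
trace is a connected subgraph of $G$. Let $N$ be the intersection graph of these
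traces, repeated walks being regarded as distinct vertices. The expected number of
vertices of $N$ is $\lambda n$. We shall use the Mecke formula: the expected sum of
a function over the ordered $m$-tuples of distinct points of the process is its
integral against $\nu^m$.

Let $Z(\gamma,\gamma')$ be the number of pairs $(i,j)$ with $\gamma_i=\gamma'_j$.
For $m\geq2$, put
$$I_m=\int Z(\gamma^1,\gamma^2)Z(\gamma^2,\gamma^3)\cdots
Z(\gamma^m,\gamma^1)\,d\nu^m.$$
Expand the product. The walk $\gamma^l$ is evaluated at two times $i_l$ and $j_l$,
and (\ref{marginal}) gives
$$I_m=\lambda^m\sum_{i_1,j_1,\ldots,i_m,j_m}
\tr\,P^{|i_1-j_1|+\cdots+|i_m-j_m|}.$$
There are fewer than $2k$ values of $i_l-j_l$, and each arises at most $k$ times.
By Lemma~\ref{heat},
\begin{equation}\label{chain}
I_m\leq2n\left(\Big(\frac{\Lambda B}{k}\Big)^m+\frac{(2\Lambda)^m}{S}\right).
\end{equation}

Let us count the edges of $N$. We have $\int Z\,d\nu^2=n\Lambda^2/k^2$. As
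$S\geq8k^2$, we also have $\int Z^2\,d\nu^2=I_2\leq3n\Lambda^2B^2/k^2$. By the
Cauchy--Schwarz inequality,
$$\nu^2(Z>0)\geq\frac{n\Lambda^2}{3B^2k^2}=6\lambda n.$$
Thus the expected number of edges of $N$ is at least $3\lambda n$.

Call a vertex of $N$ bad if it lies on a cycle of length at most $g$. By
(\ref{chain}) and the conditions on $k$ and $S$, the expected number of bad
vertices is at most
$$\sum_{m=3}^gI_m\leq4n\Big(\frac{\Lambda B}{k}\Big)^3+\frac{4n(2\Lambda)^g}{S}
\leq\frac{n}{2\Lambda k^2}.$$
The number of walks of the process which meet a given walk is a Poisson variable
of mean at most $\lambda k^2=\Lambda$. So the expected sum of the squares of the
degrees in $N$ is at most $\lambda n(\Lambda+\Lambda^2)\leq2\lambda n\Lambda^2$. By
the Cauchy--Schwarz inequality again, the expected number of edges incident to bad
vertices is at most
$$\left(\frac{n}{2\Lambda k^2}\cdot2\lambda n\Lambda^2\right)^{1/2}=\lambda n.$$

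Discard the bad walks. The intersection graph of the others has girth greater than
$g$. Its expected number of edges exceeds its expected number of vertices by at
least $3\lambda n-\lambda n-\lambda n=\lambda n$. For some outcome, its cycle rank
is therefore at least $\lambda n$. We conclude by Lemma~\ref{nerve}.\epr

\noindent\textbf{Proof of Theorem~\ref{minmax}}: ~Let $G$ have $n$ vertices and put
$h=\eps/2$. As long as the current graph has a set $A$ of at most $S$ vertices with
fewer than $h|A|$ outgoing edges, cut these edges and set $A$ aside. We cut at most
$\eps n/2$ edges in all. As $\kappa_S(G)>\eps$, the graph $G'$ which remains has
more than $\eps n/2$ edges, and hence more than $\eps n/\Delta$ vertices. By
construction, it is an $(h,S)$-expander.

The numbers $B$, $\Lambda$, $k$ and $1/\lambda$ in (\ref{param}) are bounded by
fixed powers of $2\Delta/\eps$. We can thus choose $C$ so that
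$M\geq32\Lambda^2k^2$ and $M\geq\Delta/(\eps\lambda)$. Then
Proposition~\ref{soup} applies to $G'$. It gives a subgraph $Y$ of girth greater
than $g$ and cycle rank at least $n/M$.

Discard the components of $Y$ which are trees. Each of the others has more than $g$
vertices, so there are at most $n/g$ of them. If $g\geq2M$, their union satisfies
$$|E|-|V|\geq\frac nM-\frac ng\geq\frac{n}{2M}\geq\frac{|V|}{2M}.$$
This proves the last assertion.\epr

\section{The obstructions to operator norm localization}

In this section, we prove the main theorem. To make our graphs regular, we use the
following theorem of Pyber, R\"odl and Szemer\'edi \cite{PRS}. For each $d$ there
is $c_d$ such that every graph with $n$ vertices, maximal degree $D\geq2$ and at
least $c_dn\log D$ edges has a non-empty $d$-regular subgraph.

\begin{lem}\label{regular}
For all $\Delta$ and $\eta>0$ there is $L\in\N$ with the following property. Let
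$Y$ be an $\eta$-dense graph of degree at most $\Delta$ and girth greater than
$g\geq L$. Then
\begin{itemize}
\item[(i)] $Y$ contains an $L$-subdivision of a cubic graph of girth greater than
$g/L$;
\item[(ii)] some $4$-regular graph of girth greater than $g/L$ has an injective
$L$-Lipschitz map to a component of $Y$.
\end{itemize}
\end{lem}
\bpr Replace $Y$ by an $\eta$-dense subgraph with as few vertices as possible, and
put $t=\lceil1/\eta\rceil$. Then $Y$ is connected, is not a cycle, and has no vertex
of degree less than $2$. It has no path of $t$ vertices of degree $2$, since
deleting them would remove at most $t+1\leq(1+\eta)t$ edges. Hence, if $g\geq2t$,
then $Y$ is a $t$-subdivision of a graph $Y_1$ with degrees between $3$ and
$\Delta$ and girth greater than $g/t$.

Choose an integer $q$ with $q/2\geq\max\{c_3,c_4\}\log(\Delta(\Delta+1)q)$, and put
$L=2(\Delta+1)qt$. The vertices of $Y_1$ can be partitioned into connected sets
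with between $q$ and $(\Delta+1)q$ elements. Indeed, root a spanning tree,
repeatedly cut off a smallest set which consists of a vertex and all its remaining
descendants and has at least $q$ elements, and add what is left to the last set.

The girth of $Y_1$ is greater than $2(\Delta+1)q$. So each set induces a tree, and
two sets are joined by at most one edge. A set with $s$ elements has at least
$3s-2(s-1)>q$ outgoing edges. Contracting the sets gives a graph $Y_2$ with degrees
between $q$ and $\Delta(\Delta+1)q$. A cycle of length $l$ in $Y_2$ lifts to a cycle
of length at most $Ll$ in $Y$, so the girth of $Y_2$ is greater than $g/L$.

By the choice of $q$, the graph $Y_2$ has a cubic subgraph and a $4$-regular
subgraph. Choosing one vertex in each set gives (ii). For (i), consider in each set
used by the cubic subgraph the endpoints of its three edges, and join them to their
median in the tree induced by that set.\epr

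For a metric space $X$, let $X_r$ be the graph on $X$ in which distinct points are
adjacent if their distance is at most $r$. It has bounded degree.

\begin{thm}\label{main}
For a metric space $X$ of bounded geometry, the following are equivalent.
\begin{itemize}
\item[(i)] $X$ does not have the operator norm localization property.
\item[(ii)] $X$ does not have the metric sparsification property.
\item[(iii)] For some $r$ and $\eta>0$, the graph $X_r$ has $\eta$-dense subgraphs of
arbitrarily large girth.
\item[(iv)] For some $L$, finite cubic graphs of arbitrarily large girth admit
injective $L$-Lipschitz maps to $X$.
\end{itemize}
If $X$ is a connected graph of bounded degree with its path metric, they are also
equivalent to the following.
\begin{itemize}
\item[(v)] For some $\eta>0$, the graph $X$ has $\eta$-dense subgraphs of arbitrarily
large girth.
\item[(vi)] For some $L$, the graph $X$ contains $L$-subdivisions of finite cubic
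graphs of arbitrarily large girth.
\end{itemize}
\end{thm}
\bpr By Proposition 4.1 of \cite{CTWY}, (i) implies (ii). By Lemma~\ref{regular},
(iii) implies (iv) and (v) implies (vi). Clearly (vi) implies (iv), and (iv) implies
(i) by Proposition~\ref{obstruct}. It remains to prove that $X$ has the metric
sparsification property if (iii) fails, or if $X$ is a graph and (v) fails.

Suppose that, for each $\eta$, the $\eta$-dense subgraphs of a given $X_r$ have
bounded girth. Given $\eps$, take $M$ as in Theorem~\ref{minmax}, and take an
integer $g\geq2M$ which bounds these girths for $\eta=1/(2M)$. By that theorem, all
finite subgraphs of $X_r$ satisfy $\kappa_S\leq\eps$ for $S=\lceil M^g\rceil$. Hence
Lemma~\ref{weights} applies to $X_r$.

Let $m\in\N$ and let $\mu$ be a finite measure on $X$. If (iii) fails, apply
Lemma~\ref{weights} to $X_m$ with $\theta=1/2$. The components of $X_m-D$ are at
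mutual distance greater than $m$, have diameter at most $mS$, and carry at least
half of the measure.

Now let $X$ be a graph for which (v) fails, and let $N$ bound the cardinality of the
balls of radius $m$. Apply Lemma~\ref{weights} to $X_1$, with $\theta=1/(2N)$ and
the measure $\mu'(x)=\mu(B(x,m))$. The $m$-neighborhood $D'$ of $D$ satisfies
$$\mu(D')\leq\mu'(D)\leq\theta N\mu(X)=\mu(X)/2.$$
Remove $D'$ from each component of $X-D$. The resulting sets are at mutual distance
greater than $m$ and have diameter at most $S$. In both cases, $S$ does not depend
on $\mu$.\epr

Note that this gives a proof of the equivalence of (i) and (ii) which does not pass
through property A. Since operator norm localization is equivalent to property A
\cite{S}, and property A of a finitely generated group is equivalent to exactness of
its reduced $C^*$-algebra \cite{HR,Oz}, we obtain the following.

\begin{cor}\label{groups}
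Let $\Gamma$ be a group with any finite generating set. Then $\Gamma$ is exact if
and only if, for every $\eta>0$, the finite subgraphs of its Cayley graph with
average degree at least $2+\eta$ have bounded girth.
\end{cor}

Whyte \cite{Wh} characterized non-amenable spaces by the existence of a free action
of the free group $F_2$ with bounded displacement. Here bounded displacement means
that $\sup_xd(x,sx)<\infty$ for each $s\in F_2$. For operator norm localization,
free orbits are replaced by finite orbits which are more and more nearly free.

\begin{cor}
A metric space $X$ of bounded geometry fails the operator norm localization property
if and only if $F_2$ acts on $X$ with bounded displacement and with finite orbits
whose Schreier graphs have arbitrarily large girth.
\end{cor}
\bpr Such an action gives (iii) of Theorem~\ref{main}, with $\eta=1$. Conversely,
assume (iii). The number of vertices of an $\eta$-dense graph is at least its girth.
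So, after deleting a fixed finite subset of $X$, the $\eta$-dense subgraphs of $X_r$
of large enough girth are still $\frac\eta2$-dense. We can therefore find disjoint
$\frac\eta2$-dense subgraphs with girth tending to infinity. By
Lemma~\ref{regular}, we get disjoint finite $4$-regular graphs on subsets of $X$,
with edges of bounded length and girth tending to infinity. By Petersen's theorem,
each is the edge-disjoint union of two spanning $2$-regular subgraphs. Orienting
their cycles defines two permutations, which we extend by the identity to the rest
of $X$.\epr

Proposition~\ref{soup} also applies to an ordinary expander with $n$ vertices, with
$S=\lfloor n/2\rfloor$. Thus the graphs of any expanding sequence contain, for large
$n$, bounded subdivisions of cubic graphs of girth at least a constant times
$\log n$. We do not know the best exponent $C$ in Theorem~\ref{minmax}.

\section{Applications to Thompson's groups}

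In this section, we examine the condition of Corollary~\ref{groups} in Thompson's
group $V$. The result applies as well to its finitely generated subgroups, such as
$F$ and $T$. In a general graph of bounded degree, an $\eta$-dense subgraph with $n$
vertices has girth $O(\log n)$ by Lemma~\ref{balls}, and we have just seen that this
order is attained. Exactness of $V$ would mean a bound independent of $n$.

\begin{thm}\label{thompson}
Fix a finite generating set of $V$. For every $\eta>0$ there are $c,C>0$ such that
every $\eta$-dense subgraph of the Cayley graph with $n\geq16$ vertices has girth at
most
$$\exp\left(C(\log\log n)^{1-c}\right).$$
\end{thm}

The proof uses Valiant's method for reducing the depth of a directed graph \cite{V}.
Let $\mathcal{C}=\{0,1\}^{\N}$. For a finite binary word $u$, let
$\iota_u:\mathcal{C}\to\mathcal{C}$ be the map $\xi\mapsto u\xi$. By a code we mean a
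finite set $U$ of words such that the sets $\iota_u(\mathcal{C})$, $u\in U$,
partition $\mathcal{C}$.

\begin{defn}
A chart is an injective map $\varphi:\mathcal{C}\to\mathcal{C}$ for which there is a
code $U$ such that each $\varphi\iota_u$, $u\in U$, is of the form $\iota_w$. Its size
$|\varphi|$ is the least cardinality of such a code. Its children are the charts
$\varphi\iota_0$ and $\varphi\iota_1$.
\end{defn}

The group $V$ consists of the bijective charts. If $|\varphi|>1$, then $|\varphi|$ is
the sum of the sizes of the children. If $|\varphi|=1$, then both children have size
$1$.

Suppose that some charts are declared to be frozen. We put
$\Phi(\varphi)=\{\varphi\}$ if $\varphi$ is frozen, and
$\Phi(\varphi)=\Phi(\varphi\iota_0)\cup\Phi(\varphi\iota_1)$ otherwise.

\begin{lem}\label{freeze}
Let $m,K\geq2$ be integers. There is a random set of frozen charts such that each
chart $\varphi$ of size at most $m$ is frozen with probability at most $2/K$, the
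recursion defining $\Phi(\varphi)$ always terminates, and
$$|\Phi(\varphi)|\leq N:=\left\lceil2^KK^{4(\log_2m)^{1-1/K}}\right\rceil.$$
\end{lem}
\bpr We only consider charts of size at most $m$. Define the Strahler number
$a(\varphi)$ as follows. It is $0$ if $|\varphi|=1$. Otherwise it is the larger of the
values of $a$ on the children if these differ, and their common value plus one if
they agree. Then $a(\varphi)\leq\log_2|\varphi|$. Let $l$ be the least integer with
$2^l>\log_2m$, and write the values of $a$ with $l$ binary digits.

Let $|\varphi|>1$. At most one child has the value $a(\varphi)$, and exactly one
smaller value occurs among the children. Call the type of $\varphi$ the most
significant position at which this smaller value differs from $a(\varphi)$. Let
$d(\varphi)$ be the number of successive steps from $\varphi$ to a child with the
same value of $a$. For a chart $\iota_w$ of size $1$, let $d(\iota_w)$ be the length
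of $w$.

Choose uniformly a residue $\rho$ modulo $K$ and a set $J$ of $\lfloor l/K\rfloor$
positions. Freeze $\varphi$ if $d(\varphi)\equiv\rho$, or if $|\varphi|>1$ and its type
is in $J$. This has probability at most $2/K$. Let $a'(\varphi)$ be the number
obtained from $a(\varphi)$ by deleting the digits in $J$. Then
$$a'(\varphi)<2^{l-\lfloor l/K\rfloor}\leq4(\log_2m)^{1-1/K}.$$
If $\varphi$ is not frozen, a child with a smaller value of $a$ also has a smaller
value of $a'$.

We show by induction on $a(\varphi)$ that the recursion terminates and that
$|\Phi(\varphi)|\leq2^KK^{a'(\varphi)}$. If $a(\varphi)=0$, the recursion stops after
fewer than $K$ generations. Let $a(\varphi)>0$, with $\varphi$ not frozen. Start from
$\varphi$ and pass to the child with the same value of $a$ as long as it exists and
is not frozen. As $d$ decreases by one at each step, this chain has at most $K-1$
members. They have at most $K$ children outside the chain. Each of these is frozen or
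has smaller values of both $a$ and $a'$. The bound follows.\epr

\noindent\textbf{Proof of Theorem~\ref{thompson}}: ~We may assume that $\eta\leq1$.
The edges of the Cayley graph join $x$ to $xs$, where $s$ is a generator or the
inverse of one. Let $\Delta$ bound the degree. Choose $r$ such that, for each such
$s$ and each word $u$ of length $r$, we have $s\iota_u=\iota_{u'}$ for some word $u'$.
For fixed $s$, the words $u'$ form a code with $2^r$ elements. Replacing a chart by
its two children increases the total size by at most one. Hence
$$|xs|\leq\sum_u|x\iota_{u'}|\leq|x|+2^r.$$

Let $Y$ be an $\eta$-dense subgraph with $n$ vertices. By Lemma~\ref{balls}, it has a
$\frac{2\eta}3$-dense subgraph $Y'$ of radius at most $6\Delta\eta^{-1}\log n$. After
a left translation, all vertices of $Y'$ have size at most an integer $m=O(\log n)$.
Apply Lemma~\ref{freeze} with $K=\lceil3\Delta2^{r+2}/\eta\rceil$.

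Let $x$ and $xs$ be adjacent in $Y'$. Consider the charts $xs\iota_v$, where $v$ has
length less than $r$, and the charts $x\iota_v$, where $v$ is a proper prefix of one
of the words $u'$. There are fewer than $2^{r+1}$ of them. If none is frozen, then
$$\Phi(xs)=\bigcup_u\Phi(xs\iota_u)=\bigcup_u\Phi(x\iota_{u'})=\Phi(x).$$
So $\Phi(x)\neq\Phi(xs)$ with probability at most $2^{r+2}/K\leq\eta/(3\Delta)$. For
some outcome, at most $\frac\eta3|V(Y')|$ edges of $Y'$ join different level sets of
$\Phi$. One of these level sets then spans an $\frac\eta3$-dense subgraph $Y''$.

The set $\Phi(x)$ is of the form $\{x\iota_u:u\in U\}$ for a code $U$. The element $x$
is determined by $U$ and by the bijection from $U$ to $\Phi(x)$. There are at most
$4^q$ codes with $q$ elements. So $Y''$ has at most $4^NN!\leq(4N)^N$ vertices. By
Lemma~\ref{balls}, its girth is at most $1+12\Delta\eta^{-1}N\log(4N)$. The same bound
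holds for $Y$, which proves the theorem with $c=1/K$.\epr

Whether the bound in Theorem~\ref{thompson} can be replaced by a constant remains
open. By Corollary~\ref{groups}, this is precisely the question whether $V$ is exact.

\end{document}
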